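\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Mres}{Main Result}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\begin{document}
\title[Edge effects for arbitrary boards and weights]{Edge effects on domino statistics\\ for arbitrary boards and arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A {\em board} is a finite set of squares of the infinite checkerboard that can be tiled by dominoes. Give every possible domino $e$ a weight $\omega_e\in[e^{-A},e^A]$, and choose a tiling of the board with probability proportional to the product of its weights. How much can the edge of the board do to the probability of a small pattern far away from it?

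For equal weights, Kenyon \cite{Ken} computed these probabilities for rectangles and Helfgott \cite{Hel} for the Aztec diamond, where they depend on the location \cite{CEP,CJY}. Cohn, Kenyon and Propp \cite{CKP} proposed a general explanation. The edge determines the large-scale shape of the height function of the tiling, and they conjectured that local statistics depend only on the slope of this {\em limit shape}. For periodic weights there is a single candidate for each non-extreme slope \cite{She,KOS}. Aggarwal \cite{Agg} proved the conjecture for uniform lozenge tilings, and Berggren and Borodin \cite{BB} proved it for doubly periodic Aztec diamonds. Work on non-periodic weights has centered on special random families, such as those of \cite{BPZ,DV}.

We answer the question for all boards and all bounded weights, which need be neither periodic nor random. The conjectured answer turns out to be false in this generality, but only by one degree of freedom. Besides fixing the limit shape, the edge can bias a choice between two local states. It can do nothing more.

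Call the corners of the squares {\em points}. The {\em local law} at a point $x$ is the law of the set of dominoes within a fixed distance $r$ of $x$. A {\em flip} is a $2\times2$ block covered by two parallel dominoes. Height functions are recalled in Section 2.

\begin{Mres}
For all $A,r,\eta>0$ there are $\delta>0$ and $n_0$ with the following property. Let three boards with the same weights contain a box $Q$ of side $n\ge n_0$. Suppose that their mean height functions, normalized to agree at one point of $Q$, differ by at most $\delta n$ on $Q$. Then at all but $\eta n^2$ points $x$ of $Q$, either
\begin{enumerate}
\item[(a)] in each board, the probability of a flip within distance $r$ of $x$ is less than $\eta$; or
\item[(b)] one of the three local laws at $x$ is at total variation distance less than $\eta$ from a convex combination of the other two.
\end{enumerate}
Three boards cannot be replaced by two. For a suitable fixed $A$, there are weights on arbitrarily large square boards such that moving one boundary square changes the mean height by at most $1$, and yet takes the probabilities of a positive proportion of all dominoes from above $0.9$ to below $0.1$, at places where {\rm(a)} fails.
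\end{Mres}

Alternative (a) sets aside the frozen part of the board. For stationary ergodic weights, such as quasi-periodic or independent ones, we obtain a sharper statement (Theorem \ref{thm:erg}). Every non-extreme slope has one or two phases, and the local statistics of any board are a mixture of the phases of the local slope. Both numbers occur. For periodic weights, including equal ones, this gives the conjecture of Cohn, Kenyon and Propp at all but a vanishing proportion of the points of non-extreme slope (Corollary \ref{cor:per}).

The argument has three steps.
\begin{enumerate}
\item Show that two tilings with the same limit shape, seen from a typical point, differ along cycles and at most one infinite path.
\item Show that three phases cannot differ pairwise along one infinite path.
\item Build weights for which such a path exists and fills a positive part of the plane.
\end{enumerate}

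The first step adapts Sheffield's combination \cite[Ch.~8]{She} of cluster swapping with the argument of Burton and Keane \cite{BK}. For periodic weights, Sheffield excludes the last path by a non-coexistence theorem for positively associated percolation \cite[Ch.~9]{She}; see \cite{GHZ} for a related theorem without translation invariance. Here the path cannot be excluded. The second step, which is the main new idea, uses positive association to give the path an orientation. The geometry of the third step is suggested by the thickened trees of H\"aggstr\"om and Mester \cite{HM}.

\section{The superposition of two tilings}

\subsection{Heights and phases}

Identify the set of points with $\Z^2$, and let $\Gamma=(2\Z)^2$. Neighboring points are joined by a {\em side}, which is crossed by exactly one possible domino. When we move along a side with a white square on our left, the {\em height} of a tiling falls by $3/4$ if a domino crosses the side, and rises by $1/4$ otherwise. We choose colors so that horizontal steps from even points have white on the left. Heights take values in $\theta(x)+\Z$ for a fixed $\Gamma$-periodic function $\theta$. Tilings of the plane correspond to height functions up to additive integers. Maxima and minima of height functions are height functions.

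The possible slopes form the square $N=\{s:|s_1|+|s_2|\le1/2\}$. For $s\in N$ and real $u$, put
\[
p_{s,u}(x)=\theta(x)+\bigl\lfloor s\cdot x+(\tfrac14-|s_1|)\mathbf 1_{x\text{ odd}}+u-\theta(x)\bigr\rfloor .
\]
Checking the four steps from an even point shows that this is a height function. It is within $2$ of $s\cdot x+u$.

A {\em box} $Q$ of side $n$ is a translate of $\{0,\dots,n\}^2$. A board contains $Q$ if it contains all squares touching $Q$. A {\em configuration} is a height function $h$ on $Q$, up to additive integers. Its weight $w(h)$ is the product of the weights of its dominoes that lie inside $Q$. We write $Z(\partial h)$ for the total weight of the configurations with the same boundary values. The {\em Gibbs law} with these boundary values gives $h$ probability $w(h)/Z(\partial h)$.

The symmetric difference of two configurations $h,h'$ consists of disjoint {\em strands}, across which $D=h'-h$ jumps by one. In a box, a strand is a cycle or an arc with both ends on the boundary. In the plane it is a cycle or a doubly infinite path. Each strand contributes $0$ or $\pm1$ to $D(x)-D(y)$. {\em Exchanging} the two tilings along a strand reverses this contribution, and preserves $w(h)w(h')$ and the increments of $h+h'$. For two independent tilings of one board all strands are cycles, with independent fair signs. Hence, in any box contained in the board,
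\begin{equation}\label{eq:var}
\operatorname{Var}\bigl(h(x)-h(y)\bigr)\le |x-y|_1 .
\end{equation}

A law on $k$-tuples of tilings of the plane is {\em Gibbs} if, given everything outside a box, the $k$ tilings inside are independent with their Gibbs laws. A {\em phase} is a Gibbs law on single tilings with trivial tail field. We use the following standard facts \cite[Ch.~7]{Geo}. For a Gibbs tuple $(M_1,\dots,M_k)$, the Gibbs laws in growing boxes with boundary values taken from $M_i$ converge almost surely to a phase $\pi(M_i)$. Given these phases, the $M_i$ are independent with laws $\pi(M_i)$. A product of phases has trivial tail field.

A {\em stationary Gibbs tuple} is a random $(\omega,M_1,\dots,M_k)$ whose law is $\Gamma$-invariant and which is Gibbs given $\omega$. By the ergodic theorem and the Lipschitz bound on heights, each $M_i$ has a {\em slope} $S_i\in N$, possibly random, with $h_i(x)=S_i\cdot x+o(|x|)$. A {\em finite modification} changes finitely many dominoes. A function is {\em insensitive} if, almost surely, no finite modification changes it. Insensitive functions are tail measurable up to null sets. Thus they are constant under a product of phases, and conditioning on them preserves the Gibbs property.

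\begin{Lem}\label{lem:mod}
Any almost sure property of a Gibbs tuple holds almost surely for all its finite modifications. Any $\Gamma$-invariant function of a stationary Gibbs tuple is insensitive.
\end{Lem}
\begin{proof}
Every modification inside a given box has positive conditional probability, and there are countably many boxes. This proves the first claim. For the second, we may assume that the function is bounded. Approximate it in $L^1$ by bounded functions of $\omega$ and finitely many dominoes. Their ergodic averages approximate it too, and are unaffected by finite modifications. So it is almost surely equal to a function that no finite modification affects. Apply the first claim to this equality.
\end{proof}

\begin{Lem}\label{lem:flip}
A stationary random tiling almost surely has no flip on the event $S\in\partial N$.
\end{Lem}
\begin{proof}
Sort dominoes into four types, according as they cross the side going east, west, north or south from an even point. If the types have frequencies $q_E,q_W,q_N,q_S$, with sum $1$, then $2S=(q_W-q_E,\,q_N-q_S)$. So $S\in\partial N$ forces $q_Eq_W=q_Nq_S=0$. By stationarity, a type of frequency zero is absent. A flip contains two opposite types.
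\end{proof}

\subsection{When is a local limit Gibbs?}

Suppose we have weights, random configurations or laws on a sequence of boxes whose sides $n$ tend to infinity. Move a uniformly chosen point of $\Gamma\cap Q$ to the origin. A {\em local limit} is a subsequential limit in law of what we then see, in the product topology. Local limits exist by compactness and are $\Gamma$-invariant.

We will exchange strands that reach the boundary, and this destroys the Gibbs property in the box. We therefore need a weaker property that survives. For a law $\rho$ on $k$-tuples of configurations, put
\[
F(\rho)=\text{entropy}(\rho)+\E_\rho\sum_i\log w(h_i).
\]
If the weights are random, $\rho$ is the law given $\omega$, and we average over $\omega$.

\begin{Def}
Fix $s\in N$. A sequence of laws $\rho_n$ is {\em flat} if $\osc_Q(h_i-s\cdot x)/n\to0$ in probability for each $i$, where $\osc$ is the maximum minus the minimum. It is {\em optimal} if it is flat and $F(\rho_n)\ge F(\rho_n')-o(n^2)$ for every flat sequence $\rho'_n$ with the same boxes and weights.
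\end{Def}

In a local limit of a flat sequence, $\E S_i=s$. A product of optimal sequences is optimal, because entropy is subadditive.

\begin{Lem}\label{lem:clamp}
Let $s$ be interior to $N$. Let $Z^*(\varepsilon)$ be the total weight of the configurations $g$ with $\osc_Q(g-s\cdot x)\le\varepsilon n$. If $\osc_{\partial Q}(h-s\cdot x)\le\varepsilon n$, then
\[
\log Z^*(\varepsilon)\le\log Z(\partial h)+C(\varepsilon n+1)n,\qquad C=C(s,A).
\]
Consequently, a flat sequence that has the Gibbs law given its boundary values is optimal.
\end{Lem}
\begin{proof}
Normalize $g$ on $Q$, and $h$ on $\partial Q$, to be within $\varepsilon n+1$ of $s\cdot x$. Choose $\kappa>0$ so that the four slopes $s\pm(\kappa,0)$, $s\pm(0,\kappa)$ lie in $N$. A minimum and a maximum of four functions $p_{\cdot,\cdot}$ give height functions $U$ and $L$ within $2$ of
\[
s\cdot x-\varepsilon n-3+\kappa\dist(x,\partial Q)\quad\text{and}\quad s\cdot x+\varepsilon n+3-\kappa\dist(x,\partial Q),
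\]
respectively. The function $\tilde g=\bigl(g\wedge(h\vee U)\bigr)\vee(h\wedge L)$ equals $h$ on $\partial Q$. It equals $g$ wherever $\kappa\dist(x,\partial Q)\ge2\varepsilon n+6$. The remaining layer has $m=O((\varepsilon n+1)n)$ sides. So $g\mapsto\tilde g$ is at most $2^m$ to one, and changes weights by a factor of at most $e^{Am}$. This proves the inequality.

Now let $\rho_n$ be flat and Gibbs, and let $\rho'_n$ be flat. Entropies and logarithms of weights are $O(n^2)$, so events of vanishing probability contribute $o(n^2)$. If $\varepsilon_n\to0$ slowly enough, then
\[
F(\rho'_n)\le k\,\E\log Z^*(\varepsilon_n)+o(n^2)\le\E\sum_i\log Z(\partial h_i)+o(n^2)\le F(\rho_n)+o(n^2).\qedhere
\]
\end{proof}

\begin{Lem}\label{lem:gibbs}
Every local limit of an optimal sequence is a stationary Gibbs tuple.
\end{Lem}
\begin{proof}
Fix a box $B$. Let $d(v)$ be the mean relative entropy of the law in $B+v$, given its boundary values, with respect to the Gibbs law. Take disjoint translates $B+v\subset Q$ and resample them independently from their Gibbs laws. The sequence stays flat. Since entropy is subadditive and decreases under conditioning, $F$ increases by at least $\sum_v d(v)$. This sum is therefore $o(n^2)$.

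The translates of $B$ fall into boundedly many disjoint families, so the average of $d(v)$ over all of them tends to zero. By Pinsker's inequality, the limiting joint law of $\omega$ and the configurations in $B$ is unchanged by resampling in $B$. As $B$ is arbitrary, the limit is Gibbs.
\end{proof}

\subsection{Why is there at most one infinite path?}

Suppose two tilings of the plane differ along at least one infinite path. Each point is then surrounded by finitely many cycles, so we can write
\[
D=D_\infty+\sum_{\text{cycles }c}\pm\mathbf 1_{\text{inside of }c},
\]
where $D_\infty$ jumps only across infinite paths. The corners of the squares of an infinite path form two infinite connected sets, one on each side of it. We call them its {\em banks}. No cycle surrounds a point of a bank, so $D=D_\infty$ there.

Say that the paths {\em alternate} if $D_\infty$ takes exactly two values. In that case we always normalize $D$ so that these values are $0$ and $1$. If the paths alternate both before and after a finite modification, then $D$ changes at only finitely many points, as one sees by looking far along a bank. A {\em cluster} is a component for nearest-neighbor adjacency. An infinite cluster is {\em one-ended} if removing a finite set always leaves exactly one infinite component.

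\begin{Lem}\label{lem:alt}
Let a stationary Gibbs pair have interior slopes and alternating infinite paths. Then $\{D\ge1\}$ and $\{D\le0\}$ each have a unique infinite cluster, both clusters are one-ended, and there is exactly one infinite path.
\end{Lem}
\begin{proof}
For small $\kappa>0$ and any $a$, there is a height function $K$ within $2$ of $S'\cdot x+a-\kappa|x|_\infty$. Replacing $h'$ by $h'\vee K$ is a finite modification. It adds finitely many points to $\{D\ge1\}$, and for large $a$ the new set contains any given box. In the same way, by raising $h$, we can remove finitely many points from $\{D\ge1\}$, including all those in a given box.

The number of infinite clusters of $\{D\ge1\}$ is at least one, and is insensitive by Lemma \ref{lem:mod}. If it is finite, adding a large box shows that it is one. If it is infinite, adding a box that meets three of them creates a cluster with at least three ends. But in a stationary percolation on $\Z^2$ there is almost surely no such cluster (\cite{BK}; see \cite[Exercise 7.24]{LP}), and by Lemma \ref{lem:mod} there is none after a finite modification. So the infinite cluster is unique. It stays unique when we remove a box as above, so it is one-ended. The same holds for $\{D\le0\}$.

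If there were several infinite paths, we could choose two that are not separated by a third. Say $D_\infty=0$ between them. Their outer banks lie in $\{D\ge1\}$, and any route from one to the other meets an inner bank, where $D=0$. This contradicts uniqueness.
\end{proof}

\begin{Prop}\label{prop:one}
A stationary Gibbs pair with equal interior slopes has at most one infinite path.
\end{Prop}
\begin{proof}
By conditioning, we may assume that the slope is a constant $s$ and that infinite paths exist. The restrictions of the pair to growing boxes are flat and Gibbs, hence optimal.

The arcs cut the box into regions, which can be colored in two colors. Exchange some arcs so that $D$ always rises when we cross from the first color to the second. The contribution of the arcs to $D$ now takes at most two values. There are at most $2n$ arcs, so $F$ has dropped by at most $2n\log2$. Every region reaches the boundary, where the cycles contribute nothing. It follows that the contribution of the cycles is everywhere at most the original $\osc_Q D$, which is $o(n)$. Since $h+h'$ is unchanged, the new sequence is flat, and therefore optimal.

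Take a joint local limit of the old pair, its set of infinite paths, and the new pair. The new pair is Gibbs by Lemma \ref{lem:gibbs}, and has the same strands as the old one. A fixed window around the random center meets a cycle that reaches $\partial Q$ with probability tending to zero. So, in the window, the arcs are exactly the pieces of infinite paths, and in the limit these paths alternate.

The two new slopes have sum $2s$. They are equal, because the new $D$ is bounded on the banks, which have positive density. Lemma \ref{lem:alt} now applies.
\end{proof}

With irregular weights, the slope seen from a typical point need not be the large-scale slope. Nevertheless, two tilings must agree about it.

\begin{Prop}\label{prop:slope}
In any local limit of an optimal sequence of pairs, almost surely either $S=S'$, or $S$ and $S'$ lie on one side of $N$.
\end{Prop}
\begin{proof}
Exchange every strand in the box independently with probability $1/2$. This does not decrease $F$. Given the strands, the new $D(x)-D(y)$ is a sum of at most $|x-y|_1$ independent signs. So the new sequence is flat, and hence optimal. In a joint local limit the new pair is Gibbs and satisfies $\E(D(x)-D(y))^2\le|x-y|_1$. Both its slopes thus equal $(S+S')/2$. Unless $S$ and $S'$ lie on one side of $N$, this slope is interior, and Proposition \ref{prop:one} leaves at most one infinite path.

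The old pair has the same strands. If $S\ne S'$, then for every $j$ its sets $\{D\ge j\}$ and $\{D<j\}$ both contain unbounded cones. Finite cycles cannot separate these cones. So there is an infinite path at every level $j$, a contradiction.
\end{proof}

\section{A topological problem}

Can three phases differ pairwise along a single infinite path? We first show that they would have to be stacked within one unit of height.

A {\em lift} of a phase $\mu$ is a measurable choice of height function $\hat h$ for $\mu$-almost every tiling, such that a finite modification changes $\hat h$ at only finitely many points. Write $\hat\mu$ for the law of $\hat h$, and $\preceq$ for stochastic order on every finite set of points. A law is {\em positively associated} if increasing events are nonnegatively correlated.

\begin{Lem}\label{lem:lift}
Let $M,M'$ be independent samples of phases $\mu,\nu$ for the same weights. If they almost surely have no infinite path, then $\mu=\nu$. If they almost surely have exactly one, then both phases have lifts, and all lifts are positively associated. For any lifts there is then an integer $m$ such that
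\[
D=\hat h'-\hat h-m\quad\text{almost surely},\qquad \hat\mu+m\preceq\hat\nu\preceq\hat\mu+m+1 .
\]
\end{Lem}
\begin{proof}
Exchange finitely many cycles, chosen by looking only at the positions of the strands. This is a finite modification and an involution that preserves weights, so it preserves the law of the pair. If there is no infinite path, exchange the cycles that meet a given window. This shows that $\mu$ and $\nu$ agree there.

Suppose there is one infinite path. Fix a typical $M'$ and a height function $g$ for it. Then $g-D$ is a lift of $\mu$. We lift $\nu$ in the same way. For any lifts, $\hat h'-\hat h-D$ is constant in space and insensitive, so it is a deterministic integer $m$. Exchange the cycles that surround some point of a given finite set. On that set, $\hat h'$ becomes $\hat h+m+D_\infty$. Since $D_\infty\in\{0,1\}$, both inequalities follow.

Given a lift outside the interior of a box, it has the Gibbs law inside. Its tail events are insensitive, hence trivial. By the backward martingale theorem, its law is a limit of Gibbs laws on height functions with fixed boundary values. These are positively associated by the FKG inequality \cite{FKG}, because $w(h\vee g)\,w(h\wedge g)=w(h)\,w(g)$.
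\end{proof}

Stationarity enters through the next lemma. Let $X$ be a set of points with a unique infinite cluster, which is one-ended. For finite $B$, write $X(B)$ for the infinite cluster of $X\setminus B$.

\begin{Lem}\label{lem:boxes}
Take finitely many stationary random sets $X$ of this kind, and $\varepsilon>0$. There are disjoint boxes $B_1,B_2,B_3$ such that, with probability more than $1-\varepsilon$, every $X(B_1\cup B_2\cup B_3)$ is adjacent to all three boxes.
\end{Lem}
\begin{proof}
A large box $B$ is adjacent to $X(B)$ with probability close to one. It is therefore enough to prove the following claim and apply it twice. For finite sets $B,B'$, with probability tending to one as $v\to\infty$ in $\Gamma$, the neighbors of $B$ in $X(B)$ and the neighbors of $B'+v$ in $X(B'+v)$ all lie in $X(B\cup(B'+v))$.

By stationarity we need only treat a neighbor $u$ of $B$. The set $X(\emptyset)\setminus X(B')$ is finite, so
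\[
\Pb\bigl(u\in X(\emptyset)\setminus X(B'+v)\bigr)=\Pb\bigl(u-v\in X(\emptyset)\setminus X(B')\bigr)\to0 .
\]
Thus, outside an event of vanishing probability, if $u\in X(B)$ then $X$ contains a path from $u$ to infinity that avoids $B'+v$. The last neighbor $u'$ of $B$ on this path lies in $X(B\cup(B'+v))$. All neighbors of $B$ in $X(B)$, including $u$ and $u'$, are joined within a finite random subset of $X(B)$ that does not depend on $v$. This subset misses $B'+v$ with probability tending to one.
\end{proof}

Fix three disjoint boxes. A {\em tripod} in a set $Y$ consists of three lattice paths that start at a common center and are otherwise disjoint. The $i$th path ends in $B_i$, and all points other than the three ends lie in $Y\setminus(B_1\cup B_2\cup B_3)$. The {\em sign} of the tripod is the cyclic order in which the paths leave the center. If a cluster of $Y\setminus(B_1\cup B_2\cup B_3)$ is adjacent to all three boxes, then $Y$ has a tripod.

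Tripods in disjoint sets have opposite signs. Indeed, joining their ends inside the boxes gives three internally disjoint arcs between the two centers. In the plane, such arcs have opposite cyclic orders at their two ends.

\begin{Prop}\label{prop:two}
In a stationary Gibbs triple with equal interior slopes, almost surely two of the three phases $\pi(M_i)$ coincide.
\end{Prop}
\begin{proof}
Suppose not, and condition on the invariant event that the phases $\pi_i=\pi(M_i)$ are distinct. The number of infinite paths of a pair is insensitive, so it is constant given the weights and phases. By Proposition \ref{prop:one} and Lemma \ref{lem:lift}, it is one. Let $D_{ij}$ be $h_j-h_i$, normalized as before, and let $X_{ij}=\{D_{ij}\ge1\}$. Its complement is $X_{ji}$.

By Lemmas \ref{lem:alt} and \ref{lem:boxes}, we can choose boxes so that all six sets $X_{ij}$ have tripods with probability more than $0.99$. Fix typical weights and phases given which this probability is still more than $0.99$. The three tilings are now independent.

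Choose lifts so that the integers of Lemma \ref{lem:lift} satisfy $m_{12}=m_{13}=0$. Since $m_{32}=-1-m_{23}$, we may assume that $m_{23}\ge0$. If $m_{23}\ge1$, then
\[
\hat\pi_1+1\preceq\hat\pi_2+1\preceq\hat\pi_3\preceq\hat\pi_1+1,
\]
and $\pi_1=\pi_3$. Hence $m_{23}=0$. We have
\begin{equation}\label{eq:order}
\hat\pi_1\preceq\hat\pi_2\preceq\hat\pi_3\preceq\hat\pi_1+1,\qquad X_{ij}=\{\hat h_j>\hat h_i\}\ \text{ for }i<j .
\end{equation}

Let $i<j$. The events that $X_{ij}$ has a positive tripod and that it has a negative tripod are both increasing in $(\hat h_j,-\hat h_i)$, which is positively associated. If both occur, $X_{ji}$ has no tripod. So the product of their probabilities is less than $0.01$, while the sum is more than $0.99$. One sign $\sigma_{ij}$ therefore occurs with probability more than $0.89$, and the other with probability less than $0.1$. It follows that
\begin{equation}\label{eq:opp}
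\Pb(X_{21}\text{ has a tripod of sign }\sigma_{12})<0.11 .
\end{equation}

By \eqref{eq:order} and independence, both $X_{12}$ and $X_{23}$ are stochastically smaller than $X_{13}$. Hence $\sigma_{12}=\sigma_{13}=\sigma_{23}$. But $X_{23}=\{\hat h_3>\hat h_2\}$ is also stochastically smaller than $\{\hat h_1+1>\hat h_2\}=X_{21}$. So the probability in \eqref{eq:opp} is more than $0.89$, a contradiction.
\end{proof}

We can now return to finite boards.

\begin{Thm}\label{thm:main}
The statement about three boards in the Main Result holds.
\end{Thm}
\begin{proof}
Otherwise there are counterexamples with $n\to\infty$ and $\delta\to0$. Let $P^1_n,P^2_n,P^3_n$ be the laws of their tilings, and let $P_n$ be the average. Call a point {\em bad} if (a) and (b) both fail there. Rescale $Q$ to the unit square, and divide heights by $n$. Along a subsequence, the three mean heights converge uniformly to one Lipschitz function $H$. By \eqref{eq:var} and the Lipschitz bound, so does the height under $P_n$, in probability. We may also assume that the bad points in some class modulo $\Gamma$ have a limiting density $\beta$ with positive integral.

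Choose an interior Lebesgue point $y$ of $\beta$ at which $\beta(y)>0$ and $H$ is differentiable. Put $s=\nabla H(y)$. On boxes that shrink to $y$ slowly enough, $P_n$ is flat, and the proportion of bad points stays bounded below. Take a local limit $(\omega,P^1,P^2,P^3)$ on these boxes. The $P^i$ and their average $P$ are Gibbs laws for $\omega$. Badness is a closed condition, so some fixed point is bad with positive probability.

Take independent samples of $P$. If $s\in\partial N$, their slopes lie in $\partial N$, because they have mean $s$. By Lemma \ref{lem:flip} there are no flips, and no point is bad. So $s$ is interior. By Lemma \ref{lem:clamp}, Proposition \ref{prop:slope} applies to any two of the samples.

When there is a bad point, $P$ gives positive probability to flips, hence to interior slopes. Proposition \ref{prop:slope} then shows that $P$ is concentrated on a single interior slope. Apply Proposition \ref{prop:two} on the invariant event that this is so. Three independent samples of $P$ never have three distinct phases, so $P$ is a mixture of at most two phases. As $P^i\le3P$, each $P^i$ is a mixture of the same two. Thus one $P^i$ is a convex combination of the others, and no point is bad after all.
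\end{proof}

\section{Stationary weights}

What are the two states, when the weights have some regularity? In this section the law of $\omega$ is $\Gamma$-invariant and ergodic. For a square $Q\subset\mathbb R^2$, we write $nQ$ for its dilate, rounded to a box with vertices in $\Gamma$.

\begin{Thm}\label{thm:erg}
For every interior slope $s$ there is a set $\Phi_s(\omega)$ of one or two phases, defined for almost every $\omega$ and commuting with $\Gamma$, with the following properties.
\begin{enumerate}
\item Stationary Gibbs tilings of slope $s$ exist, and the phase of every such tiling lies in $\Phi_s(\omega)$.
\item For almost every $\omega$, the following holds for all sequences of boards $R_n$. Suppose that $R_n/n$ covers a fixed neighborhood of $y$, and that the rescaled mean heights converge there to a function which is differentiable at $y$, with interior gradient $s$. Take a local limit of the weights and the law of the tiling on $nQ$, where $Q\ni y$ is a square with rational vertices. Then let $Q$ shrink to $y$. In every resulting limit $(\omega',P)$, the weights $\omega'$ have the law of $\omega$, and $P$ is a mixture of the phases in $\Phi_s(\omega')$.
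\end{enumerate}
\end{Thm}

The convergence assumed in (2) always holds along a subsequence, and the limit is differentiable almost everywhere.

\begin{proof}
We first build optimal sequences by hand. For a rectangle $B$ with vertices in $\Gamma$, let
\[
f_t(B)=\int_0^1\log Z(\partial p_{t,u})\,du-A\cdot\text{perimeter}(B),
\]
with $Z$ computed in $B$. This function is stationary and bounded by a constant times the area. It is superadditive, because configurations with these boundary values can be glued. The ergodic theorem of Akcoglu and Krengel \cite{AK}, in the form of \cite{DM}, says that for such a function $f_t(nQ)/\text{area}(nQ)$ converges almost surely and in mean to a constant $a(t)$, for every square $Q$.

Choose rational slopes $t_j\to s$ and even integers $m_j$ such that $\E f_{t_j}(B)\ge(a(t_j)-1/j)m_j^2$ for boxes $B$ of side $m_j$. Define a law $\rho_j$ on tilings of the plane as follows. Take a grid of mesh $m_j$ with a uniform offset in $\Gamma$, and a uniform $u\in[0,1]$. Put the heights $p_{t_j,u}$ on the grid lines, and fill the cells independently with their Gibbs laws. Let $\nu_j$ be the stationary joint law of the weights and this tiling. Passing to a subsequence, we may assume that $\nu_j\to\nu$.

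Fix an $\omega$ that is typical for all rational slopes, meshes and rational squares; this requirement does not depend on $s$. Let $\ell$ be the side of $nQ$. By the ergodic theorem, as $n\to\infty$, the local limit of $\rho_j$ on $nQ$ is $\nu_j$, and
\[
F(\rho_j)\ge\bigl(a(t_j)-1/j-o(1)\bigr)\ell^2 .
\]
On the other hand, Lemma \ref{lem:clamp} with $h=p_{t_j,u}$ gives
\[
\log Z^*(\varepsilon)\le\bigl(a(t_j)+C\varepsilon+C|s-t_j|+o(1)\bigr)\ell^2 .
\]
Hence $\rho_j$ is optimal for the slope $s$ when $j\to\infty$ and $n$ grows fast enough.

Let $\nu'$ be either $\nu$ itself, or the law of $\omega'$ and a sample of $P$ for a limit as in (2). In both cases $\nu'$ is a local limit of an optimal sequence obtained by diagonal extraction. In the second case this follows from \eqref{eq:var}, differentiability and Lemma \ref{lem:clamp}. On the same boxes, add an independent sample of $\rho_j$. Pass to the limit with $j$ fixed, and then let $j\to\infty$.

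The result is the coupling of $\nu'$ and $\nu$ in which the tilings are independent given the weights. For fixed $j$ this holds because $\rho_j$ depends continuously on the weights. It persists as $j\to\infty$, because the law of the weights is fixed, so that conditional probabilities under $\nu'$ can be approximated in $L^1$ by continuous functions of the weights. By one more diagonal extraction, this coupling is a local limit of an optimal sequence of pairs.

The conditional law of a slope given the weights is $\Gamma$-invariant, hence constant. So the two slopes $S,S'$ are independent, each with mean $s$. By Proposition \ref{prop:slope}, they are equal or lie on one side of $N$.

Take first $\nu'=\nu$. If $S\in\partial N$ almost surely, then any two slopes in its support share a side. The whole support then lies in one side, which is impossible since $s$ is interior. So $S$ is interior with positive probability, and independence forces it to be the constant $s$. Thus $\nu$ is a stationary Gibbs tiling of slope $s$. For the other choice of $\nu'$ it now follows that $S'=s$.

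It remains to define $\Phi_s$. Given any stationary Gibbs tiling of slope $s$, apply Proposition \ref{prop:two} to three copies that are independent given $\omega$. The conditional law of its phase consists of one or two atoms, and their number is constant by ergodicity. Choose such a tiling with as many atoms as possible, and let $\Phi_s(\omega)$ be its set of atoms. Mixing its law with that of any other cannot add atoms. This proves (1). Since $S'=s$, it also proves (2).
\end{proof}

\begin{Cor}\label{cor:per}
Let the weights be periodic, and let $\mu_s$ be the ergodic Gibbs law of interior slope $s$. In the situation of Theorem \ref{thm:erg}(2), the proportion of points of $nQ$ whose local law is at distance more than $\eta$ from that of $\mu_s$ tends to zero, for every $\eta>0$, as $n\to\infty$ and then $Q$ shrinks to $y$.
\end{Cor}
\begin{proof}
Apply the theorem to a uniformly random $\Gamma$-translate of the weights. Each member of $\Phi_s$ is invariant under twice any period, and is ergodic because its tail is trivial. Sheffield \cite[Ch.~9]{She} proved that, for any lattice of periods, there is exactly one ergodic Gibbs law of each interior slope. So $\Phi_s=\{\mu_s\}$.
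\end{proof}

\section{A board with two phases}

We need a path that covers a positive part of a square and keeps a logarithmic distance from itself.

\begin{Lem}\label{lem:path}
There is a constant $C$ such that, for every $k\ge1$, some lattice square of side at most $3\cdot2^k$ contains a self-avoiding path $z_0,\dots,z_{T-1}$ with $T\ge4^k$, with both ends on the boundary, and with
\[
|i-j|\le C^{|z_i-z_j|_1}\qquad\text{for all }i,j.
\]
Every node of the path is within distance $2$ of a node of the square that is not on the path.
\end{Lem}
\begin{proof}
Start with the Hilbert path through $\{0,\dots,2^k-1\}^2$. It visits each dyadic square in a single stretch, which begins and ends at two different corners of that square. Move columns $x-1$ and $x$ to distance $2+v(x)$, where $2^{v(x)}$ is the largest power of two dividing $x$. Do the same with the rows, and fill in the stretched edges. A dyadic square of side $2^d$ now contains at most $9\cdot4^d$ nodes. Nodes with both coordinates in the new gaps are not on the path, which gives the last assertion.

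Two original nodes at distance at most $d$ lie in one dyadic square of side $2^d$. So they are at most $9\cdot4^d$ steps apart. Now let $d=|z_i-z_j|_1\ge1$. If both nodes are within $d$ steps of original nodes, then $|i-j|\le2d+9\cdot4^{3d}$.

Otherwise one of them lies more than $d$ from both ends of its stretched edge. This edge crosses a gap of width $2+v$ with $v>d$, and the other node is on an edge crossing the same gap. Suppose the edges were different. Their ends on one side of the gap would lie in one dyadic square of side $2^d$. They would also be the first and last nodes of a dyadic square of side $2^v$, which is impossible. So the edges coincide, and $|i-j|=d$.
\end{proof}

Replace every node of this square by a $2\times2$ block, obtaining a square board $R^0$. Let $b_0$ be a black square of the first block that lies on the edge of the board. Let $w_i$ be the white square of block $z_i$ on the side facing the next block, or on an outer side if $i=T-1$. Let $b_{i+1}$ be its neighbor across that side. Then
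\[
b_0,w_0,b_1,w_1,\dots,w_{T-1},b_T
\]
is a path of squares, and $b_T$ lies just outside $R^0$. Let $R^1$ be the board obtained by moving the square $b_0$ to $b_T$.

The two remaining squares of each block $z_i$ form a domino. Cover every other block by two horizontal dominoes. All these {\em background} dominoes get weight $1$. Give $w_ib_{i+1}$ weight $1$ and $w_ib_i$ a weight $\alpha_i$, to be chosen. All other dominoes are {\em light}, with a small fixed weight $\varepsilon$.

Let $K$ be the Kasteleyn matrix, whose rows are white squares and whose columns are black squares. Its entries are the weights, with a minus sign for vertical dominoes in odd columns. On either board, a domino $wb$ has probability $|K(w,b)K^{-1}(b,w)|$ \cite{Ken}. After changing signs of rows and columns, we may assume that $K(w_i,b_i)=-\alpha_i$, and that $K=1$ on the background and on the $w_ib_{i+1}$.

Eliminate the background squares. Their block of $K$ is the identity plus a matrix whose rows and columns have $\ell^1$ norm at most $4\varepsilon$. The Schur complement has entries
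\[
G_{ij}=\mathbf 1_{j=i+1}-\alpha_i\mathbf 1_{j=i}+E_{ij},\qquad 0\le i<T,\quad 0\le j\le T.
\]
Here $E_{ij}$ is a signed sum over walks from $w_i$ to $b_j$ that alternate between light and background dominoes. It does not depend on the $\alpha_i$, and it vanishes for $j=T$. There are at most $4^m$ walks with $m$ light steps, and they have length $2m-1$. If $w_i$ and $b_j$ are at distance $d$, then by Lemma \ref{lem:path}, for small enough $\varepsilon$,
\[
|E_{ij}|\le2(4\varepsilon)^{(d+1)/2}\le4\sqrt\varepsilon\,(1+|i-j|)^{-4}.
\]

Now choose $\alpha_i=1+\sum_jE_{ij}=1+O(\sqrt\varepsilon)$, so that the rows of $G$ sum to zero. Writing $(\Delta f)_i=f_{i+1}-f_i$, we have
\[
(Gf)_i=(\Delta f)_i+\sum_jE_{ij}(f_j-f_i).
\]
Each $f_j-f_i$ is a sum of consecutive differences. So $G=(I+E')\Delta$, where every column of $E'$ has $\ell^1$ norm at most $8\sqrt\varepsilon\sum_{t\ge1}t(1+t)^{-4}$. Let $e_i$ be the $i$th unit vector. Any solution of $Gf=e_i$ then satisfies
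\[
\|\Delta f-e_i\|_1=O(\sqrt\varepsilon),
\]
uniformly in the size of the board.

The entries $f_j=K^{-1}(b_j,w_i)$ form such a solution, with $f_T=0$ for $R^0$ and $f_0=0$ for $R^1$. Hence $f_i=-1+O(\sqrt\varepsilon)$ in the first case, and $f_i=O(\sqrt\varepsilon)$ in the second. The domino $w_ib_i$ thus has probability $1-O(\sqrt\varepsilon)$ in $R^0$, and $O(\sqrt\varepsilon)$ in $R^1$.

In both cases all $|f_j|$ are at most $2$. The formula for the inverse of a block matrix then shows that each background domino has probability $1-O(\varepsilon)$. So every block off the path is a flip with probability more than $1/2$. Finally, tilings of $R^0$ and $R^1$ differ along one path, from $b_0$ to $b_T$, and along cycles with fair signs. Their mean heights, normalized at a common point, therefore differ by at most $1$. We have obtained the first half of the following theorem.

\begin{Thm}\label{thm:ex}
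The last assertion of the Main Result holds. Moreover, there are bounded stationary ergodic weights and an interior slope $s$ for which $\Phi_s$ has two elements.
\end{Thm}
\begin{proof}
For the second half, take a local limit $(\omega,P^0,P^1)$ of the weights and the two laws as $k\to\infty$. Any two independent samples, from the same law or not, satisfy $\E(D(x)-D(y))^2\le1+|x-y|_1$. So $P^0$ and $P^1$ are concentrated on one and the same slope. With positive probability, $P^0\ne P^1$ and both allow flips. Pass to an ergodic component on which this happens. The slope is then constant, and it is interior by Lemma \ref{lem:flip}. By Theorem \ref{thm:erg}(1), $P^0$ and $P^1$ are different mixtures of the phases in $\Phi_s(\omega)$.
\end{proof}

\section{In perspective}

The convex combination in the Main Result is needed. In the example, both boards have the same partition function, because every maximal minor of $\Delta$ is $\pm1$. Join $b_T$ to $b_0$ by a corridor one square wide, with unit weights, that runs outside $R^0$ and touches it nowhere else. Inside $R^0$, the law of this third board is exactly the average of the other two.

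Our arguments use compactness, so they give no rate for $\delta$ or $n_0$ in terms of $\eta$. They concern most points rather than every point, and they take the limit shape as given. We also leave open how many slopes can have two phases for one ergodic law of the weights. Lemma \ref{lem:lift} shows that such phases have lifts, that is, they are smooth in the sense of \cite{She}. A proof that almost every slope is rough would therefore show that, at almost every slope, the slope alone determines the local statistics.

\end{document}
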